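# Dimension and universality of Lipschitz-free spaces over $\mathbb R^n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\mathcal F(\mathbb R^m)$ does not embed isomorphically into $\mathcal F(\mathbb R^n)$ when $m>n$, and that the spaces $C^1([0,1]^n)$ are pairwise non-isomorphic. We also prove that $\mathcal F(\mathbb R^3)$ contains almost isometric, almost 1-complemented copies of all finite-dimensional normed spaces. Hence the Wasserstein-1 space over $\mathbb R^3$ is universal for finite metric spaces, and the dual spaces $\mathrm{Lip}_0(\mathbb R^n)$, $n\ge3$, are all isomorphic.

## 1. Introduction

For a pointed metric space $M$, let $\mathrm{Lip}_0(M)$ be the space of real Lipschitz functions vanishing at the base point. Its canonical predual is the Lipschitz-free space $\mathcal F(M)$.

Aliaga [2] found the extreme points of the ball of $\mathcal F(M)$ for compact $M$ by localizing de Leeuw's integral representation with Lipschitz weights. The extreme point problem has since been solved in general [4]. We apply the same localization to operators, and address two basic problems of the isomorphic theory.

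**The dimension problem.** *Can $\mathcal F(\mathbb R^m)$ and $\mathcal F(\mathbb R^n)$ be isomorphic when $m\ne n$?*

Naor and Schechtman [20], building on Kislyakov [18], proved that $\mathcal F(\mathbb R^2)$ does not embed into $\mathcal F(\mathbb R)=L_1$. Recently Mason [19] distinguished $\mathcal F(\mathbb R^n)$ from $\mathcal F(\ell_2)$, and Kania and Kąkol [16] proved that $\mathcal F(\mathbb R^2)$ does not embed into $\mathcal F(\mathbb R\times\mathbb Z)$. Every case with distinct $m,n\ge2$ is recorded as open in [19], as is the same problem for $\mathrm{Lip}_0(\mathbb R^n)$; see also [3, 7].

The analogous problem for $C^1([0,1]^n)$ goes back to Banach. There too, dimension one had been distinguished from the others [12, 18].

**The universality problem.** *Does $\mathcal F(\mathbb R^n)$ have finite cotype?*

Failure of finite cotype is equivalent to all finite metric spaces embedding with bounded distortion into the Wasserstein space $(\mathcal P_1(\mathbb R^n),W_1)$. Bourgain [6] asked the question for $n=2$ and proved that $\mathcal P_1(\ell_1)$ is universal in this sense. Andoni, Naor and Neiman [5] embedded the $1/p$-snowflake of every finite metric space into $\mathcal P_p(\mathbb R^3)$ for $p>1$. They left open whether $\mathcal P_1(\mathbb R^n)$ is universal for any finite $n$.

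We solve the first problem in all dimensions and the second for all $n\ge3$.

**Theorem A.** *Let $m>n\ge1$.*

1. *$\mathcal F(\mathbb R^m)$ is not isomorphic to a subspace of $\mathcal F(\mathbb R^n)$.*
2. *$C^1([0,1]^m)$ is not isomorphic to a quotient of $C^1([0,1]^n)$.*
3. *If $M$ is a compact metric space and $\mathcal F(\mathbb R^m)$ embeds isomorphically into $\mathcal F(M)$, then some Lipschitz image of $M$ in $\mathbb R^m$ has positive Lebesgue measure. In particular, $\mathcal H^m(M)>0$.*

**Theorem B.** *For every finite-dimensional normed space $Y$ and every $\varepsilon>0$ there are linear maps $S:Y\to\mathcal F(\mathbb R^3)$ and $P:\mathcal F(\mathbb R^3)\to Y$ with $PS=\mathrm{id}_Y$ and $\|S\|,\|P\|\le1+\varepsilon$.*

Let $\mathcal J=(\bigoplus_kY_k)_{\ell_1}$ be Johnson's space. Here $(Y_k)$ is a sequence that is Banach–Mazur dense in the finite-dimensional spaces, with each term repeated infinitely often.

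**Corollary C.** *Let $n\ge3$.*

1. *$\mathcal F(\mathbb R^n)$ has no finite cotype. Every finite metric space embeds into $(\mathcal P_1(\mathbb R^n),W_1)$ with distortion arbitrarily close to $1$.*
2. *$\mathrm{Lip}_0(X)\simeq\mathcal J^*$ for every separable Banach space $X$ with $\dim X\ge3$. In particular,*
$$\mathrm{Lip}_0(\mathbb R^3)\simeq\mathrm{Lip}_0(\mathbb R^n)\simeq\mathrm{Lip}_0(\ell_2)\simeq\mathrm{Lip}_0(c_0).$$
3. *$\mathrm{Lip}_0(\mathbb R^n)$ fails the approximation, Dunford–Pettis and Grothendieck properties.*
4. *$\mathcal F(\mathbb Z^n)\simeq\mathcal J$.*

We do not settle Bourgain's question in the plane, nor whether $\mathrm{Lip}_0(\mathbb R^2)\simeq\mathrm{Lip}_0(\mathbb R^3)$.

The two theorems have independent proofs. For Theorem A we represent an operator by a kernel, in the spirit of Kalton [14], and test it on high frequencies, as in the classical work on $C^1$. We localize in the target space as in [2, Lemma 11]. Theorem B starts, like [5], by wiring a complete graph in $\mathbb R^3$. The new step is a martingale construction that makes transport along the wires almost free.

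We use the following results of Kaufmann [17]: $\mathcal F(\mathbb R^n)\simeq\mathcal F([0,1]^n)$ and $\mathcal F(\mathbb R^n)\simeq\ell_1(\mathcal F(\mathbb R^n))$.

## 2. Proof of Theorem A

Put $Q=(0,1)^m$. For $\theta\in S^{m-1}$ write $w_t(x)=e^{-it\theta\cdot x}$. By the Riemann–Lebesgue lemma, $\int_Qw_th\,dx\to0$ as $t\to\infty$, uniformly for $h$ in a relatively compact subset of $L_1(Q)$.

### 2.1. Two lemmas

**Lemma 1.** *Let $Z$ be compact Hausdorff, let $H$ be a linear subspace of $C(Z;\mathbb R^n)$, and let $R:H\to\mathrm{Lip}_0(\mathbb R^m)$ be bounded and linear. There are a finite positive Radon measure $\sigma$ on $Q\times Z$, whose $Q$-marginal is absolutely continuous, and a bounded Borel map $A:Q\times Z\to\mathbb R^{m\times n}$ such that*
$$\int_Q\psi\,\nabla Ru\,dx=\int\psi(x)A(x,z)u(z)\,d\sigma(x,z)\qquad(\psi\in C_c(Q),\ u\in H).$$

*Proof.* Fix $l\le m$, and let $\Psi=\sum_i\psi_i\otimes u_i$ be a finite sum with $\psi_i\in C_c(Q)$ and $u_i\in H$. At every point $x$ where all $Ru_i$ are differentiable,
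$$\Big|\sum_i\psi_i(x)\,\partial_lRu_i(x)\Big|\le\|R\|\sup_z|\Psi(x,z)|.$$
So the functional $\Psi\mapsto\sum_i\int\psi_i\,\partial_lRu_i\,dx$ is well defined and dominated by the seminorm $\|R\|\int_Q\sup_z|\Psi(x,z)|\,dx$.

Extend it to $C_0(Q\times Z;\mathbb R^n)$ by Hahn–Banach, keeping this bound. The extension is given by an $\mathbb R^n$-valued Radon measure $\alpha_l$ with $|\alpha_l|(U\times Z)\le\|R\|\,|U|$ for all open $U\subset Q$. Take $\sigma=\sum_l|\alpha_l|$, and let the $l$-th row of $A$ be $d\alpha_l/d\sigma$. ∎

Now let $M$ be a compact metric space. Let $X$ be a unital algebra of Lipschitz functions on $M$ that separates points, with norm $\|g\|_\infty+\mathrm{Lip}(g)$. We regard functions on $Q$ or on $M$ as functions on $Q\times M$.

A *representation* of a bounded operator $R:X\to\mathrm{Lip}_0(\mathbb R^m)$ consists of

- a finite positive Borel measure $\sigma$ on $Q\times M$ with absolutely continuous $Q$-marginal,
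- a bounded operator $D:X\to L_\infty(\sigma;\mathbb R^m)$ with $D(\chi g)=\chi Dg+gD\chi$,
- a compact operator $K:X\to L_1(Q;\mathbb R^m)$,

such that
$$\int_Q\psi\,\nabla Rg\,dx=\int\psi\,Dg\,d\sigma+\int_Q\psi\,Kg\,dx\qquad(\psi\in C_c(Q),\ g\in X).\tag{1}$$
It is *degenerate* if there is a measurable $\nu:Q\times M\to S^{m-1}$ such that, for each $g\in X$, $\nu\cdot Dg=0$ holds $\sigma$-a.e.

**Lemma 2.** *If $R$ has a degenerate representation, then for almost every $\theta\in S^{m-1}$ and every $\psi\in C_c^\infty(Q)$,*
$$\lim_{t\to\infty}\ \sup_{\|g\|\le1}\Big|\int_Q\psi\,w_t\,\nabla Rg\,dx\Big|=0.$$

*Proof.* By Fubini's theorem, almost every $\theta$ satisfies $\nu\cdot\theta\ne0$ $\sigma$-a.e. Fix such a $\theta$.

Let $t_j\to\infty$ and $\|g_j\|\le1$. After passing to a subsequence, $g_j$ converges uniformly, and $w_{t_j}Dg_j$ converges weakly in $L_2(\sigma;\mathbb C^m)$ to some $B$. Then $\nu\cdot B=0$ a.e.

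For $\chi\in X$ and $\varphi\in C_c^\infty(Q)$, formula (1) gives
$$\int\varphi w_{t_j}\nabla R(\chi g_j)\,dx=\int\varphi\chi\,w_{t_j}Dg_j\,d\sigma+\int\varphi w_{t_j}g_jD\chi\,d\sigma+\int\varphi w_{t_j}K(\chi g_j)\,dx.$$
The second term tends to $0$ by Riemann–Lebesgue, because $g_j$ converges uniformly and the $Q$-marginal of $\sigma$ is absolutely continuous. The third tends to $0$ because $K$ is compact. Thus
$$\int\varphi w_{t_j}\nabla R(\chi g_j)\,dx\longrightarrow\int\varphi\chi B\,d\sigma.\tag{2}$$

Let $\eta\in\mathbb R^m$ be orthogonal to $\theta$. Since $\partial_\eta w_t=0$, the $\eta$-component of the left side of (2) equals
$$-\int(\partial_\eta\varphi)\,w_{t_j}\,R(\chi g_j)\,dx.$$
This tends to $0$, because the functions $R(\chi g_j)$ form a relatively compact set in $C(\overline Q)$.

The products $\varphi\chi$ span a dense subspace of $C_0(Q\times M)$, so $\eta\cdot B=0$ a.e. Hence $B\in\mathbb C\theta$ a.e. Since $\nu\cdot B=0$ and $\nu\cdot\theta\ne0$, we get $B=0$. Now take $\chi=1$ and $\varphi=\psi$ in (2). ∎

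Fix $\psi\in C_c^\infty(Q)$ with $\int\psi=2$, and define
$$\langle\mu_t,F\rangle=\int\psi(x)\cos(t\theta\cdot x)\,\partial_\theta F(x)\,dx,\qquad F_t(x)=t^{-1}\sin(t\theta\cdot x).$$
Integration by parts shows that $\mu_t\in\mathcal F(\mathbb R^m)$. Each $F_t$ is 1-Lipschitz, and
$$\langle\mu_t,F_t\rangle\to1.\tag{3}$$
On the other hand, if $R$ has a degenerate representation, Lemma 2 provides a $\theta$ with
$$\sup_{\|g\|\le1}|\langle\mu_t,Rg\rangle|\to0.\tag{4}$$

### 2.2. Parts 1 and 2

Let $M=[0,1]^n$ and $X=C^1(M)$, where $n<m$. Then *every* bounded operator $R:X\to\mathrm{Lip}_0(\mathbb R^m)$ has a degenerate representation. Indeed, apply Lemma 1 to the operator $\nabla g\mapsto R(g-g(0))$, and put
$$Dg(x,z)=A(x,z)\nabla g(z),\qquad Kg=g(0)\nabla R1.$$
The matrix $A$ has rank at most $n<m$, so Gram–Schmidt gives a measurable unit vector $\nu$ orthogonal to its range.

Let $S:\mathcal F(\mathbb R^m)\to\mathcal F(M)$ be bounded, and take $Rg=S^*(g-g(0))$. Smooth 1-Lipschitz functions are uniformly dense in the 1-Lipschitz functions on $M$, so they norm $\mathcal F(M)$. Thus (4) gives $\|S\mu_t\|\to0$, whereas $\liminf\|\mu_t\|\ge1$ by (3). So $S$ is not an embedding. Since $\mathcal F(M)\simeq\mathcal F(\mathbb R^n)$, part 1 follows.

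Suppose that $T:X\to C^1([0,1]^m)$ is a bounded linear surjection. Take $Rg=(Tg)\circ\pi-(Tg)(0)$, where $\pi$ is the nearest point map onto $[0,1]^m$. By the open mapping theorem, $F_t|_{[0,1]^m}=Tg_t$ for a bounded family $(g_t)_{t\ge1}$. Then (3) contradicts (4). This proves part 2.

### 2.3. Part 3

We use the following theorem of Alberti, Bate and Marchese [1, Corollary 1.5(ii) and its proof], which rests on work of De Philippis and Rindler.

> Let $\lambda$ be a finite measure on $\mathbb R^m$. Suppose that $\nabla\phi_j\to0$ weak\* in $L_\infty(\lambda)$ whenever $\phi_j\in C_c^1(\mathbb R^m)$ tend to $0$ uniformly with bounded Lipschitz constants. Then $\lambda$ is absolutely continuous.

Let $S:\mathcal F(\mathbb R^m)\to\mathcal F(M)$ be an embedding. Let $X$ consist of all Lipschitz functions on $M$, and put $Rg=S^*(g-g(0))$.

*A representation of $R$.* Let $Z$ be the Stone–Čech compactification of $\{(a,b)\in M^2:a\ne b\}$. Let $p_1,p_2:Z\to M$ extend the coordinate maps, and put $\Delta=\{p_1=p_2\}$. The de Leeuw transform $\Phi g\in C(Z)$ is the extension of $(g(a)-g(b))/d(a,b)$; see [8, 2]. Lemma 1, applied with $n=1$ to $\Phi g\mapsto Rg$, gives a measure $\hat\sigma$ on $Q\times Z$ and an $\mathbb R^m$-valued function $A$.

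Let $Kg$ be the density of the $Q$-marginal of $A\,\Phi g\,\hat\sigma|_{Q\times(Z\setminus\Delta)}$. If a bounded sequence $(g_j)$ in $X$ converges uniformly to $g$, then $\Phi g_j\to\Phi g$ pointwise off $\Delta$. Hence $Kg_j\to Kg$ in $L_1$. In particular, $K$ is compact.

Let $\sigma$ and $(Dg)\sigma$ be the images of $\hat\sigma|_{Q\times\Delta}$ and $A\,\Phi g\,\hat\sigma|_{Q\times\Delta}$ under $(x,z)\mapsto(x,p_1z)$. On $\Delta$ we have
$$\Phi\big(\phi(g_1,\dots,g_k)\big)=\sum_i\big(\partial_i\phi(g_1,\dots,g_k)\circ p_1\big)\,\Phi g_i\qquad(\phi\in C^1(\mathbb R^k)).$$
So $D$ satisfies the chain rule, and in particular the product rule. Thus $(\sigma,D,K)$ is a representation of $R$.

*Continuity of $D$.* Suppose that $(g_j)$ is bounded in $X$ and tends to $0$ uniformly. For $\chi\in X$ and $\varphi\in C_c^\infty(Q)$,
$$\int\varphi\chi\,Dg_j\,d\sigma=\int\varphi\,\nabla R(\chi g_j)\,dx-\int\varphi\,K(\chi g_j)\,dx-\int\varphi g_jD\chi\,d\sigma.$$
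All three terms tend to $0$, the first because $S^*$ is weak\* continuous. By density,
$$Dg_j\to0\quad\text{weak* in }L_\infty(\sigma).\tag{5}$$

*Conclusion.* Let $(h_k)$ be uniformly dense in the unit ball of $X$. Suppose that the vectors $Dh_k$ span a proper subspace of $\mathbb R^m$ at almost every point. Choose a measurable unit normal $\nu$ to this subspace. By (5), $\nu\cdot Dg=0$ a.e. for each $g\in X$. Then (4) gives $\|S\mu_t\|\to0$, which is impossible.

Hence there are $g=(g_1,\dots,g_m)\in X^m$ and a set $G$ with $\sigma(G)>0$ on which the matrix $J$ with columns $Dg_i$ has a bounded inverse. Let $\lambda$ be the image of $\sigma|_G$ under $(x,a)\mapsto g(a)$. On $G$ the chain rule gives
$$(\nabla\phi)\circ g=J^{-1}D(\phi\circ g).$$
By (5), $\lambda$ satisfies the hypothesis of the quoted theorem. So $\lambda$ is a nonzero absolutely continuous measure concentrated on $g(M)$. ∎

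## 3. Proof of Theorem B

It suffices to treat $Y=\mathcal F(\Gamma)$ for a finite metric space $\Gamma$. Indeed, by Godefroy and Kalton [10, Theorem 3.1], the barycentre map $\beta:\mathcal F(Y)\to Y$ has a linear isometric right inverse. Approximate it by an operator $U$ with range in $\mathcal F(\Gamma)$, where $\Gamma\subset Y$ is finite. Then $U(\beta U)^{-1}$ and $\beta$ factor $\mathrm{id}_Y$ through $\mathcal F(\Gamma)$ with norms arbitrarily close to $1$.

So let $\Gamma=\{1,\dots,q\}$ have metric $d$ and base point $1$, and let $y_u\in Y=\mathcal F(\Gamma)$ be evaluation at $u$. The unit ball of $Y$ is the absolutely convex hull of
$$E=\{(y_v-y_u)/d(u,v):u<v\}.$$
Fix a Euclidean norm $|\cdot|\ge\|\cdot\|$ on $Y$. We also write $|\cdot|$ for the standard Euclidean norm on $\mathbb R^E$.

### 3.1. Networks

A *flow* $T$ is a finite sum of oriented axis-parallel segments in $\mathbb R^3$ with coefficients in $\mathbb R^E$. Equivalently, it is a family of compactly supported step functions $T_L:L\to\mathbb R^E$ on finitely many axis-parallel lines $L$. A line *carries* $T$ if $T_L\ne0$. The boundary is defined by $\partial[a,b]=\delta_b-\delta_a$. For $y\in E$, let $T^y$ be the $y$-coordinate of $T$, and put
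$$\mathbf M(T)=\max_{y\in E}\sum_L\int_L|T^y_L|.$$
Then $\|\partial T^y\|_{\mathcal F(\mathbb R^3)}\le\mathbf M(T)$.

A map $f:\mathbb R^3\to Y$ is *admissible* if it is Lipschitz, compactly supported, and piecewise affine with finitely many pieces on each axis-parallel line. For admissible $f$ and a flow $W$, put
$$\Lambda_i(f)=\operatorname{ess\,sup}\|\partial_if\|,\qquad c_i(W,f)=\sum_{L\parallel e_i}\|W_L\|_{L_2(L)}\,\|\partial_if\|_{L_2(L)}.$$
The $L_2$ norms use $|\cdot|$ and are taken over the whole line. The quantity $c_i$ is subadditive in each argument.

A *network* is a triple $(f,C,W)$, where $f$ is admissible and $C,W$ are flows, for which there is a linear map $S$ from $Y$ to the finitely supported measures on $\mathbb R^3$ with
$$\partial(C+W)^y=Sy,\qquad\int f\,d(Sy)=y\qquad(y\in E).$$
We think of $C$ as the part of the flow that is charged by its mass, and of $W$ as wires.

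The network has *stage* $j\in\{0,1,2,3\}$ if $C$ uses only directions $i\le\max(j,1)$ and $W$ uses only directions $i>j$. A stage $j$ network is *$\varepsilon$-good* if
$$\mathbf M(C)\le1+\varepsilon,\qquad\Lambda_1(f)\le1+\varepsilon,$$
$$\Lambda_i(f)\le\varepsilon\quad(2\le i\le j),\qquad c_i(W,f)\le\varepsilon\quad(i>j).$$

At stage 3 we have $W=0$. An $\varepsilon$-good network then gives $\|S\|\le1+\varepsilon$ and $\mathrm{Lip}(f)\le1+3\varepsilon$. The linearization $P$ of $f-f(0)$ satisfies $PS=\mathrm{id}_Y$. So Theorem B follows from the next two lemmas.

**Lemma 3.** *For every $\varepsilon>0$ there is an $\varepsilon$-good network of stage $0$.*

**Lemma 4.** *Let $j\in\{1,2,3\}$. If $\eta$-good networks of stage $j-1$ exist for all $\eta>0$, then $\varepsilon$-good networks of stage $j$ exist for all $\varepsilon>0$.*

### 3.2. Proof of Lemma 3

For $u<v$ choose intervals $[t_{uv},t'_{uv}]$ of length $d(u,v)$, at mutual distances greater than $\operatorname{diam}\Gamma$. There is a compactly supported, piecewise affine, 1-Lipschitz curve $\gamma:\mathbb R\to Y$ with $\gamma(t_{uv})=y_u$ and $\gamma(t'_{uv})=y_v$.

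For $y=(y_v-y_u)/d(u,v)$, give the coefficient $1/d(u,v)$ to the path
$$(0,u,u)\to(t_{uv},u,u)\to(t_{uv},v,u)\to(t'_{uv},v,u)\to(t'_{uv},v,v)\to(0,v,v).$$
Let $C^y$ be its third segment and $W^y$ the rest. Then $\mathbf M(C)=1$, and the boundaries are given by the linear map $Sy_u=\delta_{(0,u,u)}-\delta_{(0,1,1)}$.

Put $h(s)=\min\{1,(2-|s|/\rho)_+\}$ and $\chi_u(x)=(1-|x_2-u|)_+(1-|x_3-u|)_+$. Define
$$f(x)=\Big(h(x_2)h(x_3)-\sum_u\chi_u(x)\Big)\gamma(x_1)+\sum_u\chi_u(x)\,h(x_1)\,y_u.$$
This map is admissible. For large $\rho$, the coefficients of the 1-Lipschitz curves $\gamma$ and $h\,y_u$ are nonnegative, independent of $x_1$, and have sum at most $1$. Hence $\Lambda_1(f)\le1$. Also $f(0,u,u)=y_u$, so $(f,C,W)$ is a network.

On the lines carrying $W$ we have, for large $\rho$,
$$f(s,u,u)=f(t_{uv},s,u)=h(s)y_u,\qquad f(t'_{uv},v,s)=h(s)y_v.$$
Since $W$ does not depend on $\rho$, we get $c_i(W,f)=O(\rho^{-1/2})$ for $i=1,2,3$. ∎

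### 3.3. Proof of Lemma 4

We repeatedly place small copies of the network along its own $e_j$-wires. Their useful contributions add up, while the fluxes they put on these wires cancel like the steps of a random walk.

Fix $0<\alpha<1/2$, put $\eta=\alpha^3/3$, and take an $\eta$-good network $(f,C,W)$ of stage $j-1$.

**Copies.** Let $\Psi(x)=a+(r_1x_1,r_2x_2,r_3x_3)$, where $r_i=r$ for $i\le j$ and $r_i=\kappa r$ for $i>j$. Write $\Psi_\#$ for the operation that moves segments by $\Psi$ and keeps their coefficients. The *copy of weight $p>0$* is
$$(\tilde f,\tilde C,\tilde W)=(r\,f\circ\Psi^{-1},\ p\,\Psi_\#C,\ p\,\Psi_\#W).$$
A change of variables gives
$$\begin{gathered}\int\tilde f\,d\,\partial(\tilde C+\tilde W)^y=pr\,y,\qquad\mathbf M(\tilde C)=pr\,\mathbf M(C),\\ c_i(\tilde W,\tilde f)=pr\,c_i(W,f)\ \text{ for all }i,\qquad\Lambda_i(\tilde f)=\Lambda_i(f)\ \text{ for }i\le j.\end{gathered}\tag{6}$$
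None of these quantities depends on $\kappa$.

**Step 1: preparing the network.** We make four changes, keeping the same notation.

(a) If $j\ge2$, then $C$ has no segments in direction $j$. Stretch the coordinate $x_j$, keeping the coefficients of the flows and the values of $f$, until $\Lambda_j(f)\le\eta$. This leaves $\mathbf M(C)$, all $c_i$, and the other $\Lambda_i$ unchanged.

Let $\mathcal L$ be the set of lines parallel to $e_j$ that carry $W$. If $\mathcal L$ is empty, the network is already $\eta$-good of stage $j$. So assume that it is not empty.

(b) Let $(f^+,C^+,W^+)$ be a translate of the network in direction $e_j$, so far away that the two are supported in disjoint slabs perpendicular to $e_j$. Replace the network by
$$\big(f-f^+,\ \tfrac12(C-C^+),\ \tfrac12(W-W^+)\big).$$
This is a network with the same values of $\mathbf M(C)$, $\Lambda_i$ and $c_i$. In addition,
$$\int_LW_L=0\quad(L\in\mathcal L),\qquad\int x_j\,d(Sy)=0\quad(y\in Y).\tag{7}$$

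(c) For $i\ne j$, let $A_i$ be the finite set of $i$-th coordinates of endpoints of segments of $C$ and $W$. Choose a nondecreasing, surjective, piecewise affine, $(1+\eta)$-Lipschitz map $\phi_i:\mathbb R\to\mathbb R$ that equals $a$ near each $a\in A_i$. Put $\phi_j=\mathrm{id}$, and replace $f$ by $f(\phi_1(x_1),\phi_2(x_2),\phi_3(x_3))$.

This substitution fixes all endpoints and maps each line carrying $W$ onto itself. So we still have a network, and each $\Lambda_i$ and $c_i$ grows by a factor of at most $1+\eta$. In a tube around each $L\in\mathcal L$, the map $f$ now depends only on $x_j$. We have
$$\begin{gathered}\mathbf M(C)\le1+\eta,\qquad\Lambda_1(f)\le1+3\eta,\\ \Lambda_i(f)\le2\eta\quad(2\le i\le j),\qquad c_i(W,f)\le2\eta\quad(i\ge j).\end{gathered}\tag{8}$$

(d) For $L\in\mathcal L$ put $a_L=\|W_L\|_{L_2(L)}$. Choose $b_L>\|\partial_jf\|_{L_2(L)}$ with
$$c:=\sum_La_Lb_L\le3\eta=\alpha^3.$$
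Put $p_L=\lambda a_L/b_L$, where $\lambda$ is chosen so that $\sum_Lp_L=1$. Then $\sum_La_L^2/p_L=c/\lambda$ and $\sum_Lp_Lb_L^2=c\lambda$.

Replace the network by a copy with $\kappa=1$, $r=\alpha^3/(Nc\lambda)$ and weight $1/r$. Take the integer $N$ so large that, after a translation, $f$, $C$ and $W$ are supported in the open slab $0<x_j<1$. This multiplies $\|W_L\|_2^2$ by $1/r$ and $\|\partial_jf\|_{L_2(L)}^2$ by $r$, and it preserves (7) and (8). With the same numbers $p_L$, we obtain
$$\sum_L\frac{\|W_L\|_2^2}{p_L}=\frac{Nc^2}{\alpha^3}\le N\alpha^3,\qquad\sum_Lp_L\|\partial_jf\|^2_{L_2(L)}\le\frac{\alpha^3}N.$$

Partition $[0,1]$ into finitely many intervals $J$ with two properties:

- For each $L\in\mathcal L$, both $W_L$ and $\partial_jf$ are constant on the interior of the segment $L_J=L\cap\{x_j\in J\}$.
- The $j$-th coordinate of every endpoint of a segment of $C$ or $W$ is a partition point.

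Choose a pair $(L,J)$ at random with probability $p_L|J|$. Let $\xi=\xi(L,J)$ and $\omega=\omega(L,J)$ be the values of $W_L/p_L$ and $\partial_jf$ on $L_J$. By (7), the compact support of $f$, and the bounds above,
$$\mathbb E\xi=0,\qquad\mathbb E\omega=0,\qquad\mathbb E|\xi|^2\le N\alpha^3,\qquad\mathbb E|\omega|^2\le\alpha^3/N.\tag{9}$$

**Step 2: refinement.** We build an admissible map $F$, a flow $C'$ in directions $\le j$, a flow $W'$ in directions $>j$, a number $\tau\ge0$, and a finite family of leaves.

A *leaf* consists of a segment $I$ oriented along $e_j$, a weight $p>0$, labels $U\in\mathbb R^E$ and $V\in Y$, and an open box $B$. The box is the product of the relative interior of $I$ with a small transversal square centred on $I$. Put
$$T'=C'+W'+\sum_{\text{leaves}}pU[I].$$
We maintain two properties.

- **(I)** The boxes are pairwise disjoint and contain no atom of $\partial T'$. On the box of a leaf, $F(x)=\text{const}+x_jV$.
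- **(II)** There is a linear map $S'$ with $\partial T'^y=S'y$ and $\int F\,d(S'y)=\tau y$ for $y\in E$.

Initially $F$, $C'$, $W'$ and $\tau$ are zero, and there is one leaf, with $|I|=p=1$, $U=0$ and $V=0$.

We now describe how to *refine* a leaf. Each line carrying $W'$ lies in a plane $x_j=\text{const}$. Cut the leaf along these finitely many planes, and treat the pieces one after another. The wires created for one piece will lie in its own closed slab, so the other pieces need no further cutting. We may therefore assume that no line carrying $W'$ meets $B$.

Divide $I$ into $k$ equal parts of length $r=|I|/k$. For $1\le l\le k$, take the copy of weight $p$ whose map $\Psi_l$ sends $[0,1]e_j$ onto the $l$-th part. Use the same $\kappa\in(0,1]$ for all copies. The copies lie in disjoint open slabs. For large $k$ they are supported in $B$, whatever $\kappa$ is. For $L\in\mathcal L$, the segments $\Psi_l(L_J)$ together form a transversal translate $I_L$ of $I$.

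Make the following changes.

1. Add the copies of $f$ to $F$, and the copies of $C$ to $C'$. Add to $W'$ the parts of the copies of $W$ in directions $>j$.
2. For each $L\in\mathcal L$, join the initial point of $I$ to that of $I_L$, and join the final point of $I_L$ to that of $I$. Each of these *connectors* consists of at most two transversal axis-parallel segments and has coefficient $pp_LU$. Add the segments in directions $<j$ to $C'$, and those in directions $>j$ to $W'$.
3. Replace the leaf by the leaves $\Psi_l(L_J)$, with weights $pp_L$ and labels $U+\xi(L,J)$ and $V+\omega(L,J)$. Give them thin disjoint boxes inside $B$.
4. Increase $\tau$ by $p|I|$.

The flow on the new leaves equals $\sum_Lpp_LU[I_L]$ plus the $e_j$-parts of the copies of $W$. Together with the connectors, $\sum_Lpp_LU[I_L]$ has the same boundary as $pU[I]$. So $\partial T'$ changes exactly by the addition of the boundaries of the $k$ copies, which are linear in $y$.

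Property (I) persists by (c) and the choice of the partition.

For (II), note that the new copies of $f$ vanish at the old atoms and at the atoms of the other new copies. The old $F$ equals $\text{const}+x_jV$ on $B$, so by (7) it integrates to zero against the boundary of each new copy. By (6), the pairing therefore increases by $kpr\,y=p|I|\,y$, as required.

**Claim.** *We can choose $k$, and then $\kappa$, so that $\mathbf M(C')$ increases by at most $(1+2\eta)p|I|$ and each $c_i(W',F)$, $i>j$, increases by at most $3\eta\,p|I|$.*

The copies of $C$ have total mass at most $(1+\eta)p|I|$. The connectors have mass $O(1/k)$, uniformly in $\kappa\le1$. Fix $k$ so large that the first assertion holds.

Let $i>j$, and let $F_0$ be the old map. The new map equals $F_0$ on the lines carrying old wires and on the lines carrying connectors, since these lines miss $B$. On a line in direction $i$ carrying the $l$-th copy of $W$, the new map is $F_0$ plus the $l$-th copy of $f$. By subadditivity and (6), the increase in $c_i(W',F)$ is at most
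$$p|I|\,c_i(W,f)+\sum_{s}c_i(s,F_0),$$
where $s$ runs over the weighted segments just added to $W'$.

The number of these segments and their coefficients do not depend on $\kappa$, and their lengths are $O(\kappa)$. Also $\|\partial_iF_0\|_{L_2(L)}$ is bounded uniformly in $L$, because $F_0$ is Lipschitz and compactly supported. So the last sum is $O(\sqrt\kappa)$. Together with (8), this proves the claim.

**Step 3: iteration.** Perform $N$ rounds. In each round refine, one at a time, all leaves present at the start of the round that satisfy $|V|\le\alpha$. This is a finite process. By the claim, at the end
$$\mathbf M(C')\le(1+2\eta)\tau,\qquad c_i(W',F)\le3\eta\tau\quad(i>j).\tag{10}$$

A refinement changes $F$ only inside a box on which $F=\text{const}+x_jV$ with $\|V\|\le\alpha$. There it adds disjointly supported copies of $f$. Hence, by (6) and induction,
$$\Lambda_i(F)\le\Lambda_i(f)\quad(i<j),\qquad\Lambda_j(F)\le\Lambda_j(f)+\alpha.\tag{11}$$

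The numbers $p|I|$ always form a probability distribution on the leaves. Under this distribution, the labels after $s$ rounds have the law of $(U_s,V_s)$, the random walk with independent increments distributed as $(\xi,\omega)$, stopped when first $|V_s|>\alpha$. This stopped walk is a martingale, so (9) gives
$$\mathbb E|U_N|^2\le N^2\alpha^3,\qquad\mathbb E|V_N|^2\le\alpha^3.$$
By Chebyshev's inequality, the walk has stopped by time $N$ with probability at most $\alpha$. Therefore
$$\tau=\sum_{s=0}^{N-1}\mathbb P(|V_s|\le\alpha)\ge(1-\alpha)N.$$
The flow $T_0=\sum pU[I]$ on the final leaves satisfies
$$\mathbf M(T_0)\le\mathbb E|U_N|\le\alpha N\le2\alpha\tau.$$

By (II), the triple
$$\big(F,\ \tau^{-1}(C'+T_0),\ \tau^{-1}W'\big)$$
is a network of stage $j$. By (8), (10) and (11), it is $3\alpha$-good. This proves Lemma 4, and with it Theorem B. ∎

## 4. Proof of Corollary C

We use Pełczyński's decomposition method in the following form. If two Banach spaces embed complementably into each other, and one of them is isomorphic to its own countable $\ell_1$-sum or $\ell_\infty$-sum, then they are isomorphic. Note that $\mathcal J\simeq\ell_1(\mathcal J)$. Also, every countable $\ell_1$-sum of finite-dimensional spaces embeds complementably into $\mathcal J$.

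**Part 1.** It suffices to take $n=3$. Theorem B with $Y=\ell_\infty^k$ rules out finite cotype.

Given a finite metric space $\Gamma$, take the map $S$ constructed in Section 3. The measures $Sy_u$ are finitely supported and have total mass zero. Put $\sigma=\sum_u|Sy_u|$. Then the measures $(\sigma+Sy_u)/\sigma(\mathbb R^3)$ are probability measures. By Kantorovich–Rubinstein duality, their $W_1$-distances are $\|S(y_u-y_v)\|/\sigma(\mathbb R^3)$. This embeds $\Gamma$ with distortion at most $\|S\|\|P\|$.

**Part 2.** By Theorem B, $\mathcal J$ embeds complementably into $\ell_1(\mathcal F(\mathbb R^3))\simeq\mathcal F(\mathbb R^3)$. A projection of $X$ onto a three-dimensional subspace shows that $\mathcal F(\mathbb R^3)$ embeds complementably into $\mathcal F(X)$. So $\mathcal J^*$ embeds complementably into $\mathrm{Lip}_0(X)$.

Conversely, Johnson [13] proved that the dual of every separable Banach space embeds complementably into $\mathcal J^*$. This applies to $\mathrm{Lip}_0(X)=\mathcal F(X)^*$. Since $\mathcal J^*\simeq\ell_\infty(\mathcal J^*)$, the two spaces are isomorphic.

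**Part 3.** By part 2 and Johnson's theorem, $\mathrm{Lip}_0(\mathbb R^n)$ contains complemented copies of Enflo's separable reflexive space without the approximation property [9], of $\ell_2$, and of $\ell_1$. These spaces fail the three properties respectively, and each property passes to complemented subspaces.

**Part 4.** Perturb the operator $S$ of Theorem B to an operator $S_1$ whose range is supported on a finite set of rational points, and replace it by $S_1(PS_1)^{-1}$. After a dilation, this proves Theorem B with $\mathbb Z^3$ in place of $\mathbb R^3$.

We have $\mathcal F(\mathbb Z^3)\simeq\ell_1(\mathcal F(\mathbb Z^3))$ by [11] (see also [7]), and $\mathbb Z^3$ is a Lipschitz retract of $\mathbb Z^n$. So $\mathcal J$ embeds complementably into $\mathcal F(\mathbb Z^n)$.

Conversely, Kalton's decomposition [15, Section 4] factors the identity of any $\mathcal F(M)$ through the $\ell_1$-sum of the free spaces over the balls $B(0,2^k)$, $k\in\mathbb Z$. In $\mathbb Z^n$ these balls are finite. Hence $\mathcal F(\mathbb Z^n)$ embeds complementably into $\mathcal J$, and the two spaces are isomorphic. ∎
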